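\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\hgt}{ht}
\title[Dot products up to a logarithmic factor]
{The planar dot-product problem up to a logarithmic factor}
\author{Claude}
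\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Any $N\ge2$ points of $\R^2$ determine $\gg N/(\log N)^{38}$ distinct
dot products. This is optimal apart from the logarithmic factor, and it
improves the exponents $199/295$ and $3/4$ of Lu. The same bound holds
for every nondegenerate symmetric or alternating form in characteristic
zero, provided that the points do not lie on one line through the
origin. This proves a conjecture of Iosevich, Roche-Newton, and Rudnev.
The proof applies the product formula to triangles having one side on a
line through the origin. The ratio of the two vertices on that side is
a popular ratio of the set of dot products. This controls, at all
places simultaneously, the residue classes that are too small for a
positivity argument. Whether the logarithm can be removed remains open.
\end{abstract}
\maketitle

\section{Introduction}

Let $P\subset\R^2$ be a set of $N$ points, and write
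\[
 \Lambda(P)=\{p\cdot q:p,q\in P\}.
\]
The square grid has $|\Lambda(P)|\le2N$, and no example with
$|\Lambda(P)|=o(N)$ is known. Lower bounds have stayed a power of $N$
away from this. The exponent $2/3$ follows from the
Szemer\'edi--Trotter theorem and was first exceeded by Hanson,
Roche-Newton, and Senger \cite{HRS}. Kokkinos reached $2/3+7/1425$ and
Lu reached $199/295$; see \cite{Lu1} for both results. More recently Lu
\cite{Lu2} obtained the exponent $3/4$ and noted that it can be exceeded
slightly. That paper also gives $|\Lambda(P)|\gg N/\log(2X)$ when all
directions of $P$ are those of integer vectors with coordinates bounded
by $X$. We obtain the exponent $1$ for arbitrary sets, with only a
logarithmic loss. Throughout, the constants in $\ll$, $\gg$ and
$O(\cdot)$ are absolute.

\begin{theorem}\label{thm:main}
Every set $P\subset\R^2$ of $N\ge2$ points satisfies
\[
 |\Lambda(P)|\gg\frac{N}{(\log N)^{38}}.
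\]
\end{theorem}

For a set on one line through the origin this is trivial. Otherwise it
is a special case of the next statement, which also omits self-pairs.

\begin{theorem}\label{thm:forms}
Let $k$ be a field of characteristic zero, and let $\beta$ be a
nondegenerate symmetric or alternating bilinear form on $k^2$. If
$P\subset k^2$ has $N$ points and is not contained in a line through
the origin, then
\[
 |\{\beta(p,q):p,q\in P,\ p\ne q\}|\gg\frac{N}{(\log N)^{38}}.
\]
\end{theorem}

For $k=\R$ and $k=\C$, a linear bound up to logarithms is the
conjecture of Iosevich, Roche-Newton, and Rudnev
\cite[Conjecture 1]{IRR}. They posed it on withdrawing an earlier proof
of the bound $N/\log N$. Taking $P=A\times A$ gives the following
consequence. For real sets, the previous exponents were $8/5$ for the
sum and $5/3$ for the difference \cite{Yao}.

\begin{corollary}
If $A\subset\C$ is finite and $|A|\ge2$, then both $|AA+AA|$ and
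$|AA-AA|$ are $\gg|A|^2/(\log|A|)^{38}$.
\end{corollary}

To describe the proof, suppose that there are $t$ dot products in all
and about $h$ from each pin. A typical level line
$\{q:p\cdot q=\lambda\}$ then contains at least about $K=N/h$ points.

\smallskip\noindent\textbf{The triangles.}\enspace
We consider triangles $q,\tilde q,q'$ in $P$ with two sides on level
lines and with $q=\gamma\tilde q$ for a scalar $\gamma$. This scalar is
a cross-ratio of four directions. Over a number field, each place
organizes the directions into a tree, whose edges we call cuts. The
product formula for $1-1/\gamma$ becomes an identity summed over all
cuts. For a random triangle, the cuts containing much more than a
fraction $1/K$ of the directions contribute a sum of squares, up to a
small error.

\smallskip\noindent\textbf{The small cuts.}\enspace
At a place $v$, the negative contribution of the remaining cuts is
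essentially bounded by $\bigl|\log|\gamma|_v\bigr|$. Now $\gamma$ has at
least $h$ representations as a ratio of two dot products. Such ratios
behave as if they lay in a group of rank $M\log N$, where $M=t/h$
(Lemma \ref{lem:clean}). As a result, cuts much smaller than
$1/(M\log N)$ are negligible. Since $K/M=N/t$, every cut is covered by
one of the two arguments once $N/t$ exceeds a power of $\log N$.

\smallskip\noindent\textbf{The contradiction.}\enspace
The sum of squares must therefore be small, which is a strong
equidistribution statement (Proposition \ref{prop:equi}). It says that
the random step from $q$ to $\tilde q$ has almost no component in any
direction specified in advance. But a ray has at most $N$ points, so it
splits into clusters only $O(\log N)$ steps wide. The position of $q$
in its cluster supplies a direction in which the step has a noticeable
component.

\smallskip
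Playing the product formula against a positive semidefinite count of
congruences goes back to Gallagher's larger sieve \cite{Gal}. Lu
\cite{Lu2} brought this mechanism to dot products, adapting a
machine-found argument for a problem of Erd\H{o}s and Tur\'an. The
passage to algebraic coordinates, the expression of dot products by
sums of slopes, and the random dyadic grids at infinite places all
appear there. The use of the product formula to force equidistribution
of large fibers is modeled on the proof of the weak pinned distance
theorem \cite{OAI}. The new ingredients are the choice of triangles,
the treatment of small cuts, and the concluding argument. Apart from
the product formula and the Nullstellensatz, the proof is
self-contained. We have not optimized the exponent $38$, and we do not
obtain the linear bound; see Remark \ref{rem:open}.

\section{Reduction to regular radial profiles}\label{sec:reduction}

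\begin{proposition}[The regular case]\label{prop:regular}
Let $F$ be a number field, let $\kappa\in\{1,-1\}$, and let
$X_0\subset F$ have $D\ge1$ elements. For $x\in X_0$ let
$A_x\subset F^\times$ have $m\ge1$ elements, and put $n=mD$. Let
$T\subset F^\times$ be finite and let $h\ge1$. Assume that
\begin{enumerate}
\item[(a)] for each $s\in-\kappa X_0$, the products $a(x-s)$ with
$x\in X_0\setminus\{\pm s\}$ and $a\in A_x$ take at most $2h$ values;
\item[(b)] for each $x\in X_0$ there is $T_x\subset F^\times$ with
$|T_x|\ge h$ and $A_xT_x\subseteq T$.
\end{enumerate}
Then $|T|\gg n/(\log3n)^{36}$.
\end{proposition}

\begin{proof}[Deduction of Theorem \ref{thm:forms}]
After extending $k$ and changing coordinates, we have
$\beta(p,q)=p_2q_1+\kappa p_1q_2$ with $\kappa=\pm1$. Consider the
$\Q$-algebra generated by the coordinates of the points, the inverse of
one nonzero coordinate of each difference of distinct points, and the
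inverse of one nonzero determinant $\det(p,q)$. By the Nullstellensatz
it has a homomorphism onto a number field $F$. The image of $P$ still
has $N$ points, spans the plane, and has no more values than $P$. So we
may assume $P\subset F^2$.

Let $t\ge1$ be the number of values of $\beta$ on distinct pairs, and
let $T$ be the set of the nonzero ones. For each line through the
origin, some $q\in P$ makes $\beta(\cdot,q)$ injective on that line.
Hence the line contains at most $t+1$ points of $P$. We may assume
$N>10(t+1)$. Discard the points with $p_1=0$ and write the others as
$(a,ax)$ with $a\in A_x$. For each slope $x$ that occurs, put
\[
 T_x=\{a'(x+\kappa y):y\ne\pm x,\ a'\in A_y\}.
\]
Then $1\le|T_x|\le N$, and $A_xT_x\subseteq T$ because
$\beta((a,ax),(a',a'y))=aa'(x+\kappa y)$.

Dyadic pigeonholing gives integers $m,h$ and a set $X_0$ of $D$ slopes
with
\[
 m\le|A_x|<2m,\qquad h\le|T_x|<2h\quad(x\in X_0),
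 \qquad mD\gg N/(\log N)^2.
\]
Shrink each $A_x$ to $m$ elements, leaving the sets $T_x$ unchanged.
For $s=-\kappa y$, the products in (a) lie in $\kappa T_y$. Thus
Proposition \ref{prop:regular} applies and gives
$t\gg N/(\log N)^{38}$.
\end{proof}

The rest of the paper proves Proposition \ref{prop:regular}. Let
$\delta>0$ be a sufficiently small absolute constant. No implied
constant will depend on $\delta$. Put
\begin{equation}\label{eq:parameters}
 \ell=\log3n,\quad K=\frac n{2h},\quad M=\frac{|T|}h\ge1,\quad
 \eps=\frac{\delta^3}{\ell^7},\quad
 \xi=\frac{\eps}{50M\ell},\quad \theta=\eps\xi.
\end{equation}
We suppose that $|T|\le\eps^5n/(100\ell)$ and seek a contradiction.
This supposition is equivalent to
\begin{equation}\label{eq:room}
 \frac1{\eps^2K}\le\eps\theta.
\end{equation}
It also gives $|T|\le n$ and, since $m\le|T|$ by (b), $D\ge2/\eps$.

\section{Popular ratios control all homomorphisms at once}
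\label{sec:clean}

From now on a \emph{point} is a pair $q=(x,a)$ with \emph{slope}
$x\in X_0$ and $a\in A_x$, and a \emph{pin} is an element
$s\in-\kappa X_0$. A \emph{flag} is a pair $(s,q)$ with $x\ne\pm s$.
Its \emph{value} is $a(x-s)\ne0$. A set $E$ of flags splits into
\emph{fibers}, the classes of flags with the same pin and the same
value. Distinct flags in one fiber have distinct slopes.

A \emph{triangle} in $E$ consists of pins $s,\tilde s$ and points
\[
 q=(x,a),\qquad \tilde q=(x,\tilde a),\qquad q'=(x',a')
\]
such that $(s,q),(s,q')$ lie in one fiber of $E$, and
$(\tilde s,\tilde q),(\tilde s,q')$ lie in one fiber of $E$.
Coincidences are allowed. The triangle is \emph{proper} if
$s\ne\tilde s$ and $x\ne x'$. Its \emph{four pairs} are the elements of
$\{s,\tilde s\}\times\{x,x'\}$, and its \emph{ratio} is
\begin{equation}\label{eq:ratio}
 \gamma=\frac a{\tilde a}
 =\frac{(x'-s)(x-\tilde s)}{(x-s)(x'-\tilde s)}.
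\end{equation}

By hypothesis (b), $\gamma$ is a popular ratio of $T$. Sets of popular
ratios have small dimension; see \cite{SY} and
\cite[Proposition 4.1]{San}, and compare \cite[Lemma 2.3]{Lu2}. We need
a version of this principle which tolerates errors and survives the
deletion of slopes.

\begin{lemma}[Cleaning]\label{lem:clean}
There are $X\subseteq X_0$ with $|X|\ge D/2$, and a set $E$ of flags
with slopes in $X$ and pins in $S=-\kappa X$, having the following
properties.
\begin{enumerate}
\item[(i)] Every fiber of $E$ has at least $\eps K$ flags.
\item[(ii)] For each $x\in X$, all but at most $6\eps n$ of the pairs
$(s,(x,a))$ with $s\in S$ and $a\in A_x$ belong to $E$.
\item[(iii)] Let $f:F^\times\to\R$ be a homomorphism, let
$\alpha:S\cup X\to\R$ be a function, and put
$g(s,x)=f(x-s)+\alpha(s)+\alpha(x)$. If
\[
 \sum_{s\in S,\ x\in X,\ s\ne x}\min(1,|g(s,x)|)\le\xi D^2,
\]
then $|f(\gamma)|<1$ for every triangle in $E$.
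\end{enumerate}
\end{lemma}
\begin{proof}
Start with $X=X_0$, with all flags, and with an empty list of pairs
$(f_i,g_i)$. Perform the following operations for as long as one of
them applies.
\begin{enumerate}
\item If a fiber violates (i), delete its flags.
\item If a slope $x$ violates (ii), remove it from $X$, and delete all
flags with slope $x$ or with pin $-\kappa x$.
\item If $(f,g)$ violates (iii), append it to the list as $(f_j,g_j)$,
and delete all flags with $\sum_{i\le j}\min(1,|g_i(s,x)|)>1/8$.
\end{enumerate}

We first bound the length of the list. Let $U_1,U_2,\dots$ be
independent and uniform in $[0,1)$. For $\lambda\in T$, let
$[\lambda]_j$ be the set of $\lambda'\in T$ with
$\lfloor f_i(\lambda')+U_i\rfloor=\lfloor f_i(\lambda)+U_i\rfloor$ for
all $i\le j$. Let $\Phi_j$ be the expectation of
$\sum_{\lambda\in T}\log_2|[\lambda]_j|$, so that
$0\le\Phi_j\le|T|\log_2|T|$.

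When $f_j$ is appended, some current triangle has $|f_j(\gamma)|\ge1$.
By \eqref{eq:ratio}, $f_i(\gamma)$ is a signed sum of the values of
$g_i$ on its four pairs. Its flags have survived so far, so
$\sum_{i<j}|f_i(\gamma)|\le1/2$. For each $z\in T_x$, the elements $az$
and $\tilde az$ of $T$ therefore share a class at stage $j-1$ with
probability at least $1/2$, and they never share one at stage $j$.
Whenever they share one at stage $j-1$, the class of one of them is at
least halved. There are at least $h$ such pairs, and an element of $T$
belongs to at most two. Hence $\Phi_{j-1}-\Phi_j\ge h/4$, and the list
has at most $4M\log_2|T|\le6M\ell$ entries. In particular the process
stops, and then (i)--(iii) hold.

It remains to count the removed slopes. Operation (3) affects at most
$8\cdot6M\ell\cdot\xi D^2\le\eps D^2$ pairs $(s,x)$ in total, and so
deletes at most $\eps Dn$ flags. By (a), operation (1) deletes at most
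$D\cdot2h\cdot\eps K=\eps Dn$ flags. At most $2n\le\eps Dn$ pairs
$(s,q)$ were not flags to begin with. A slope removed by operation (2)
accounts for more than $6\eps n$ of these at most $3\eps Dn$ pairs, and
different slopes account for different pairs. So at most $D/2$ slopes
are removed.
\end{proof}

Fix such $X,S,E$, and put $Z=X\cup S$. Let $\nu$ and $\nu^*$ be the
uniform probability measures on $X$ and $S$, and let
$\eta=(\nu+\nu^*)/2$. By (ii) the set $E$ is nonempty, so
$|X|\ge\eps K$ by (i). By \eqref{eq:room}, every element of $Z$ has
$\eta$-mass less than $\theta$.

\section{Cuts at the places of a number field}\label{sec:cuts}

For a place $v$ of $F$, let $|\cdot|_v$ extend the usual real or
$p$-adic absolute value of $\Q$, and let $n_v=[F_v:\Q_v]/[F:\Q]$. The
product formula says that $\sum_vn_v\log|z|_v=0$ for $z\in F^\times$.
The weights of the infinite places sum to $1$. Fix a finite set $V$ of
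places, containing the infinite ones, outside which all elements of the
sets $A_x$ and all nonzero differences in $Z$ are units.

\begin{lemma}[Random ultrametrics]\label{lem:ultra}
For each $v\in V$ there is a random ultrametric $d$ on $Z$, with law
invariant under $z\mapsto-\kappa z$, such that
\[
 \log d(z,z')=\log|z-z'|_v+e(z,z')\qquad(z\ne z'),
\]
where $e(z,z')$ has mean zero and fourth moment $O(1)$. At finite
places $e=0$.
\end{lemma}
\begin{proof}
At a finite place take $d(z,z')=|z-z'|_v$. At an infinite place, embed
$F$ in $\C$ accordingly. Shift the tiling of $\C$ by half-open unit
squares by a uniform vector in $[0,1)^2$. Obtain finer tilings by
dyadic subdivision. Obtain coarser ones by repeatedly choosing,
uniformly and independently, one of the four ways to merge squares into
$2\times2$ blocks. Finally multiply the whole system by
$2^ue^{i\vartheta}$, with $u\in[0,1)$ and $\vartheta\in[0,2\pi)$ uniform
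and independent. Let $d_0(z,z')$ be the side of the smallest square
containing $z$ and $z'$. This is an ultrametric with rotation-invariant
law.

Given $u$ and $\vartheta$, the squares of side $L\in2^{u+\mathbb Z}$
form a uniformly shifted tiling. So $d_0(z,z')\le L$ with probability
$(1-|w_1|/L)_+(1-|w_2|/L)_+$, where $w_1+iw_2=e^{-i\vartheta}(z-z')$.
It follows that $d_0(z,z')/|z-z'|$ has the same law for all
$z\ne z'$. This quotient is at least $2^{-1/2}$, and it exceeds $r$
with probability $O(1/r)$. Take $d=c_0d_0$, where the absolute constant
$c_0$ makes the mean of $e$ zero.
\end{proof}

Let $\Omega_v$ be the underlying probability space, rescaled to have
mass $n_v$, and let $\Omega$ be the disjoint union of the $\Omega_v$.
For $\omega\in\Omega_v$, write $d_\omega,e_\omega$ for the objects of
the lemma, and put $f_\omega(z)=\log|z|_v$. Define
\[
 \hgt(z)=\int_\Omega|f_\omega(z)|\,d\omega .
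\]
For the ratios of triangles this is twice the logarithmic Weil height.

Fix $\omega$. For each $u\in\R$, the closed $d_\omega$-balls of radius
$e^u$ partition $Z$. List these balls, replacing the one of $\eta$-mass
greater than $1/2$, if there is one, by its complement. For nonempty
$W\subset Z$, let $\fm_\omega(W)$ be the integral over $u$ of the number
of times $W$ is listed. The sets of positive weight are the \emph{cuts}
of $\omega$, and each of them has $\eta(W)\le1/2$. We regard
$\fm_\omega$ as a measure on the cuts. Let $\cW$ be the space of pairs
$(\omega,W)$ with the measure $d\fm_\omega\,d\omega$. The cuts with at
least two elements have finite total measure, since they occur only for
$u$ between the least and greatest values of $\log d_\omega$ on
distinct pairs.

\begin{lemma}[Cuts]\label{lem:cuts}
Any two cuts of $\omega$ are nested or disjoint. There is a function
$\alpha_\omega:Z\to\R$ such that, for $z\ne z'$,
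\begin{equation}\label{eq:gromov}
 G_\omega(z,z'):=\fm_\omega\{W:z,z'\in W\}
 =-f_\omega(z-z')-e_\omega(z,z')+\alpha_\omega(z)+\alpha_\omega(z').
\end{equation}
\end{lemma}
\begin{proof}
Any two balls are nested or disjoint. The balls of mass greater than
$1/2$ are nested, and hence so are their complements. A ball of mass at
most $1/2$ lies inside such a ball or inside its complement. This proves
the first assertion.

For large $u_1$, the number $u_1-\log d_\omega(z,z')$ is the integral
over $u\le u_1$ of $\sum_U\one_U(z)\one_U(z')$, the sum being over the
balls of radius $e^u$. If $W=Z\setminus U$, then
$\one_U(z)\one_U(z')=\one_W(z)\one_W(z')+1-\one_W(z)-\one_W(z')$.
Complements are taken only on a bounded set of $u\le u_1$, so
\eqref{eq:gromov} follows.
\end{proof}

To a triangle we attach two functions of a cut:
\[
 \chi=(\one_W(s)-\one_W(\tilde s))(\one_W(x)-\one_W(x')),\qquad
 \chi^*=(\one_W(s)-\one_W(x))(\one_W(\tilde s)-\one_W(x')).
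\]
Note that $\chi\ne0$ only if $W$ contains one of the four pairs. We
also put
\[
 r_\omega=-e_\omega(s,x)+e_\omega(s,x')+e_\omega(\tilde s,x)
          -e_\omega(\tilde s,x').
\]
This vanishes at finite places, has integral zero on each $\Omega_v$,
and satisfies $\int_\Omega r_\omega^4\,d\omega\ll1$.

\begin{lemma}[Triangle identities]\label{lem:triangle}
For every triangle and every $\omega$,
\begin{equation}\label{eq:chi}
 \int\chi\,d\fm_\omega=f_\omega(\gamma)+r_\omega,\qquad
 \int|\chi|\,d\fm_\omega=|f_\omega(\gamma)+r_\omega|.
\end{equation}
For a proper triangle, moreover,
\begin{equation}\label{eq:product}
 \int_\cW\chi^*=0,\qquad \chi^*\ge-|\chi|,
\end{equation}
and the cuts containing $s$ and $\tilde s$ but neither $x$ nor $x'$ have
total measure at most $\hgt(\gamma)+O(1)$.
\end{lemma}
\begin{proof}
The first identity follows from \eqref{eq:ratio} and
\eqref{eq:gromov}. A cut has $\chi=1$ when it separates $\{s,x\}$ from
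$\{\tilde s,x'\}$, and $\chi=-1$ when it separates $\{s,x'\}$ from
$\{\tilde s,x\}$. Two cuts of these different kinds would be neither
nested nor disjoint. So $\chi$ has one sign on the cuts of $\omega$,
which gives the second identity.

For a proper triangle the four numbers $s,\tilde s,x,x'$ are distinct.
By \eqref{eq:gromov} and the product formula,
\[
 \int_\cW\chi^*=-\sum_{v\in V}n_v
 \log\left|\frac{(s-\tilde s)(x-x')}{(s-x')(x-\tilde s)}\right|_v=0.
\]
Also $\chi^*=-1$ only on cuts separating $\{s,x'\}$ from
$\{\tilde s,x\}$, and there $\chi=-1$. This proves \eqref{eq:product}.
Consequently the set where $\chi^*=1$ has measure at most
$\int_\cW|\chi|\le\hgt(\gamma)+O(1)$, and this set includes the cuts in
the last assertion.
\end{proof}

Call a cut \emph{large} if $\eta(W)\ge\theta$, and \emph{small}
otherwise. The large cuts form a set $\cL\subset\cW$ of finite measure.
All our estimates will be relative to
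\[
 H=\int_\cL\nu(W)^2.
\]
The map $z\mapsto-\kappa z$ exchanges $\nu$ and $\nu^*$ and preserves
the law of the cuts. Hence $\int_\cL\nu^*(W)^2=H$ as well, and so
\begin{equation}\label{eq:H}
 \int_\cL\nu(W)\nu^*(W)\le\int_\cL\eta(W)^2\le H,\qquad
 \int_{\eta(W)\ge\tau}\eta(W)\le\frac H\tau\quad(\tau\ge\theta).
\end{equation}

\begin{lemma}[Separated cuts at infinite places]\label{lem:arch}
There is a set $\Omega'\subset\Omega$ of measure at least $1/3$, lying
over the infinite places, such that each $\omega\in\Omega'$ admits sets
$U_1\subseteq U_2\subset Z$ with the following properties.
\begin{enumerate}
\item[(i)] $\nu(U_1)\gg1$ and $\nu(U_2)<1/2$.
\item[(ii)] For $i=1,2$, either $U_i$ or its complement is a large cut
$W_i$ with $\fm_\omega(W_i)\ge\log2$.
\item[(iii)] Every triangle with $s,x\in U_1$ and
$\tilde s,x'\notin U_2$ has $f_\omega(\gamma)\ge1$.
\end{enumerate}
In particular $H\gg1$.
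\end{lemma}
\begin{proof}
Fix an infinite place and its embedding. Let $\rho>0$ be the least
radius of a closed disc of $\nu$-mass at least $1/2$. Covering that disc
by smaller ones, we find a disc $\Delta$ of radius $10^{-4}\rho$, with
center $z_0$ say, such that $\nu(\Delta)\gg1$. Let $Q_2$ be the grid
square containing $z_0$ whose side $L$ lies in $[\rho/2,\rho)$, and let
$Q_1$ be the one of side $L/512$. Put $U_i=Q_i\cap Z$. The minimality
of $\rho$ gives $\nu(U_2)<1/2$.

With probability at least $(1-0.2048)^2>0.6$ we have
$\Delta\subset Q_1$. With probability $0.81$ the point $z_0$ is at
distance at least $L/20$ from the boundary of $Q_2$. Let $\Omega'$
consist of the outcomes, at all infinite places, for which both events
occur. Then (i) holds. Each $U_i$ is a ball of radius $e^u$ for all $u$
in an interval of length $\log2$. Both $U_i$ and its complement have
$\nu$-mass $\gg1$, while $\theta\le\delta$. This gives (ii) and
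$H\gg1$.

The distance from $Q_1$ to the complement of $Q_2$ exceeds ten times
the diameter of $Q_1$. In (iii) we therefore have
$|x'-s|,|x-\tilde s|\ge10|x-s|$. Inserting
$|x'-\tilde s|\le|x'-s|+|s-x|+|x-\tilde s|$ into \eqref{eq:ratio} gives
$|\gamma|^{-1}\le0.21<1/e$.
\end{proof}

\section{Equidistribution in fibers and pencils}\label{sec:equi}

We work in the real Hilbert space $L^2(\cL)$. For $z,z'\in Z$ put
\[
 \phi(z)=\bigl(\one_W(z)-\nu(W)\bigr)_{(\omega,W)\in\cL},\qquad
 w(z)=\int_\cL\one_W(z)\nu(W),\qquad
 G^\cL(z,z')=\int_\cL\one_W(z)\one_W(z').
\]
Then $\int\phi\,d\nu=0$, $\int w\,d\nu=H$, and
\begin{equation}\label{eq:inner}
 \langle\phi(z),\phi(z')\rangle=G^\cL(z,z')-w(z)-w(z')+H.
\end{equation}
By \eqref{eq:H} we have $\int w\,d\nu^*\le H$. Hence
$S'=\{s\in S:w(s)\le2H\}$ contains at least half of $S$. Let $\mu$ be
the uniform probability measure on $S'$, so that $\mu\le2\nu^*$.

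We now choose a random triangle; from here on $\E$ and $\Pr$ refer to
this choice. Take $(s,q)$ uniformly among the flags of $E$ with
$s\in S'$, and take $(s,q')$ uniformly in the same fiber. Thus $q$ and
$q'$ are independent and identically distributed given the fiber. Call
$(x,q')$ the \emph{pencil} of the triple $(s,q,q')$. Let
$(\tilde s,\tilde q)$ be a conditionally independent copy of $(s,q)$
given the pencil.

For each slope in $X$ there are $m|S'|\ge n/4$ pairs $(s,q)$ with that
slope and with $s\in S'$. By Lemma \ref{lem:clean}(ii), at most a
fraction $24\eps$ of them is missing from $E$. Therefore
\begin{equation}\label{eq:laws}
 \begin{gathered}
 \text{each of the four pairs has law at most }
 (1+O(\eps))\,\mu\times\nu,\\
 \text{and each of $x,x'$ has law }(1+O(\eps))\,\nu.
 \end{gathered}
\end{equation}

Call a pencil \emph{heavy} if $x\ne x'$ and its probability is at least
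$\eps/(Dn)$. Let $\cH$ be the event that the pencil $(x,q')$ is heavy.
Each triple has probability $\ll1/(\eps KDn)$, and it is determined by
its pencil and its pin. So \eqref{eq:room} shows that
\begin{equation}\label{eq:atoms}
 \text{given a heavy pencil, each value of $s$ has probability }
 \ll\eps\theta.
\end{equation}
For given distinct $x,x'$ there are $m$ pencils, and those which are not
heavy have total probability at most $\eps/D^2$. Also, given $(s,q)$,
the event $x'=x$ has probability at most $1/(\eps K)\le\eps\theta$.
Hence, for every $\Psi\ge0$,
\begin{equation}\label{eq:light}
 \E\,\one_{\cH^c}\Psi(x,x')
 \ll\eps\iint\Psi\,d\nu\,d\nu+\eps\theta\int\Psi(z,z)\,d\nu(z).
\end{equation}
In particular $\Pr(\cH^c)\ll\eps$.

For $\tau>0$, let $J_\omega(\tau)$ be the event that one of the four
pairs lies in a cut of $\omega$ with $\eta(W)<\tau$. The cuts of this
kind containing a given pin are nested, so their union has $\nu$-mass
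less than $2\tau$. By \eqref{eq:laws}, and by H\"older's inequality at
the infinite places,
\begin{equation}\label{eq:rare}
 \Pr(J_\omega(\tau))\ll\tau,\qquad
 \E\int_\Omega\one_{J_\omega(\tau)}|r_\omega|\,d\omega\ll\tau^{3/4}.
\end{equation}

\begin{lemma}[Small cuts are negligible]\label{lem:small}
We have $\E\int_{\cW\setminus\cL}|\chi|\ll\eps H$.
\end{lemma}
\begin{proof}
Put
\[
 H_\omega=\int_{\eta(W)\ge\theta}\nu(W)\nu^*(W)\,d\fm_\omega
 +\iint_{z\ne z'}|e_\omega(z,z')|\,d\nu^*(z)\,d\nu(z').
\]
Then $\int_\Omega H_\omega\,d\omega\le H+O(1)\ll H$. Fix $\omega$ and
$L>2H_\omega/\xi$. By \eqref{eq:gromov}, the pair $f=f_\omega/L$,
$g=-(G_\omega+e_\omega)/L$ has the form required in
Lemma \ref{lem:clean}(iii). The pairs lying in a small cut of $\omega$
have $\nu^*\times\nu$-measure at most $2\theta$, so
\[
 \iint_{z\ne z'}\min(1,|g|)\,d\nu^*\,d\nu\le2\theta+H_\omega/L\le\xi.
\]
That lemma now gives $|f_\omega(\gamma)|<L$. Thus
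$|f_\omega(\gamma)|\le2H_\omega/\xi$ for every triangle in $E$ and every
$\omega$. Outside $J_\omega(\theta)$ the function $\chi$ vanishes on
the small cuts of $\omega$. By \eqref{eq:chi} and \eqref{eq:rare},
\[
 \E\int_{\cW\setminus\cL}|\chi|
 \le\E\int_\Omega\one_{J_\omega(\theta)}
    \bigl(2H_\omega/\xi+|r_\omega|\bigr)\,d\omega
 \ll\frac\theta\xi H+\theta^{3/4}\ll\eps H,
\]
since $\theta=\eps\xi\le\eps^2$ and $H\gg1$.
\end{proof}

Let $R$ be the conditional mean of $\phi(x)$ given the fiber of
$(s,q)$. On $\cH$ define
\[
 B=\E[\phi(s)\mid\text{pencil}],\qquad
 b=\sup_{\|\psi\|\le1}
   \E\bigl[\,|\langle\phi(s),\psi\rangle|\bigm|\text{pencil}\bigr].
\]
Off $\cH$ put $B=0$ and $b=0$. Note that $\|B\|\le b$.

\begin{proposition}[Equidistribution]\label{prop:equi}
We have $\E\|R\|^2+\E\,b^2\ll\eps H$.
\end{proposition}
\begin{proof}
In a heavy pencil, $b$ is the maximum of
$\|\E[\sigma_0(s)\phi(s)\mid\text{pencil}]\|$ over all choices of signs
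$\sigma_0(s)=\pm1$. Choose maximizing signs in each heavy pencil,
subtract their conditional mean, and divide by $2$. This gives a
function $\sigma$ with $|\sigma|\le1$ and conditional mean zero. The
vector $B'=\E[\sigma(s)\phi(s)\mid\text{pencil}]$, taken to be $0$ off
$\cH$, satisfies $b\le2\|B'\|+\|B\|$. We estimate in two ways the
quantity
\[
 I=\E\,\one_\cH\bigl(1+\sigma(s)\sigma(\tilde s)\bigr)\int_\cL\chi^*.
\]

The weight $1+\sigma(s)\sigma(\tilde s)$ lies in $[0,2]$. On
$\cH\cap\{s\ne\tilde s\}$ the triangle is proper, and
\eqref{eq:product} gives
$\int_\cL\chi^*\le\int_{\cW\setminus\cL}|\chi|$. When $s=\tilde s$ we
use $\chi^*\le\one_W(s)+\one_W(x)$. By \eqref{eq:atoms},
\eqref{eq:laws} and \eqref{eq:H}, this case contributes
$\ll\eps\theta\int_\cL\eta(W)\le\eps H$. Lemma \ref{lem:small}
therefore gives $I\le O(\eps H)$.

On the other hand,
$\int_\cL\chi^*=\langle\phi(s)-\phi(x),\phi(\tilde s)-\phi(x')\rangle$.
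Given the pencil, $x$ and $x'$ are fixed, while $s$ and $\tilde s$ are
independent. Since $\sigma$ has conditional mean zero,
\begin{equation}\label{eq:expand}
 I=\E\|B\|^2+\E\|B'\|^2+\E\,\one_\cH\langle\phi(x),\phi(x')\rangle
   -\E\,\one_\cH\langle\phi(s),\phi(x)+\phi(x')\rangle.
\end{equation}
Conditioning on the fiber gives
$\E\langle\phi(x),\phi(x')\rangle=\E\|R\|^2$. By \eqref{eq:inner} this
inner product is at most $\Psi=G^\cL+H$. We have
$\iint\Psi\,d\nu\,d\nu=2H$ and $\int\Psi(z,z)\,d\nu\ll H/\theta$. So
\eqref{eq:light} shows that the third term of \eqref{eq:expand} is at
least $\E\|R\|^2-O(\eps H)$.

For the last term, consider
\[
 \langle\phi(s),\phi(x)\rangle+w(x)+H=G^\cL(s,x)+2H-w(s).
\]
This function is nonnegative on $S'\times X$, and its integral against
$\mu\times\nu$ is $2H$. By \eqref{eq:laws}, its expectation restricted
to $\cH$ is at most $2H+O(\eps H)$. By \eqref{eq:laws} and
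\eqref{eq:light}, $\E\,\one_\cH(w(x)+H)\ge2H-O(\eps H)$. Hence
$\E\,\one_\cH\langle\phi(s),\phi(x)\rangle\le O(\eps H)$, and the same
holds with $x'$ in place of $x$. Altogether
$\E\|R\|^2+\E\|B\|^2+\E\|B'\|^2\ll\eps H$, as required.
\end{proof}

\section{The height of a radial ratio}\label{sec:height}

\begin{lemma}\label{lem:height}
There are absolute constants $c_1,C_1>0$ such that
$c_1H\le\hgt(\gamma)\le C_1H$ with probability $\gg1$.
\end{lemma}
\begin{proof}
By \eqref{eq:laws} and \eqref{eq:H},
$\E\int_\cL|\chi|\ll\int_\cL\mu(W)\nu(W)\ll H$. Together with
\eqref{eq:chi} and Lemma \ref{lem:small}, this gives
$\E\hgt(\gamma)\ll H$. By Markov's inequality it suffices to show that
$\hgt(\gamma)\gg H$ with probability $\gg1$. Let $H_0$ be a large
absolute constant.

\smallskip\noindent\emph{Case $H\ge H_0$.}
Let $\psi(W)=\nu(W)\one\{x,x'\notin W\}$, and put
$w'=\int_\cL\one_W(s)\psi(W)$. Then $\|\psi\|^2\le H$ and
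$0\le w'\le w(s)\le2H$. On $\cH$,
\[
 \E[w'\mid\text{pencil}]=\|\psi\|^2+\langle B,\psi\rangle
 \ge\|\psi\|^2-b\sqrt H.
\]
If $\nu(W)>3/4$, then $\nu^*(W)<1/4$ and $\mu(W)<1/2$, so that
$\E B(W)\le-1/4+O(\eps)$. By Proposition \ref{prop:equi} such cuts have
measure $O(\eps H)$. For the other cuts, conditioning on the fiber
gives
\[
 \Pr(x,x'\notin W)\ge\Pr(x\notin W)^2\ge1/16-O(\eps).
\]
It follows that $\E\,\one_\cH w'\ge H/16-O(\sqrt\eps H)\ge H/20$.

Let $Y$ be the event $\hgt(\gamma)\le10^{-4}H$, and suppose that
$\Pr(Y^c)<1/80$. Then $\E\,\one_{\cH\cap Y}w'\ge H/40$. Put
$p(W)=\Pr(Y,\ s\in W\mid\tilde s,\tilde q,q')$. The last inequality
reads $\E\,\one_\cH\langle p,\psi\rangle\ge H/40$, and Cauchy--Schwarz
gives
\begin{equation}\label{eq:plotkin}
 \E\,\one_\cH\int_\cL p(W)^2\,\one\{x,x'\notin W\}\ge\frac H{1600}.
\end{equation}
Express $p(W)^2$ by two conditionally independent copies $(s_1,q_1)$
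and $(s_2,q_2)$ of $(s,q)$. If both satisfy $Y$ and $s_1\ne s_2$, they
form with $q'$ a proper triangle whose ratio has height at most
$2\cdot10^{-4}H$. By the last assertion of Lemma \ref{lem:triangle},
this case contributes at most $H/5000+O(1)$ to the left side of
\eqref{eq:plotkin}. By \eqref{eq:atoms}, the case $s_1=s_2$ contributes
$\ll\eps\theta\int_\cL\mu(W)\ll\eps H$. This contradicts
\eqref{eq:plotkin} if $H_0$ is large enough. So $\Pr(Y^c)\ge1/80$.

\smallskip\noindent\emph{Case $H<H_0$.}
Take $\omega\in\Omega'$ and $U_i,W_i$ as in Lemma \ref{lem:arch}, and
put $\pi=\nu(U_1)(1-\nu(U_2))\gg1$. Given the fiber, the event
$\{x\in U_1,\ x'\notin U_2\}$ has probability at least
$\pi-|R(W_1)|-|R(W_2)|$. Given a heavy pencil, the event
$\{s\in U_1,\ \tilde s\notin U_2\}$ has probability at least
$\pi-|B(W_1)|-|B(W_2)|$. Hence
\[
 \Pr(f_\omega(\gamma)\ge1)\ge\pi^2-O(\eps)
 -\sum_{i=1}^2\E\bigl(|R(W_i)|+|B(W_i)|\bigr).
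\]
Since $\fm_\omega(W_i)\ge\log2$, the integral of the last sum over
$\Omega'$ is $\ll\E(\|R\|+\|B\|)\ll\sqrt{\eps H_0}$. So the set
$\{\omega\in\Omega':f_\omega(\gamma)\ge1\}$ has expected measure $\gg1$.
Its measure is at most $\min(1,\hgt(\gamma))$. Thus
$\hgt(\gamma)\gg1\gg H$ with probability $\gg1$.
\end{proof}

\section{Proof of the dot-product bound}\label{sec:proof}

We divide each ray into clusters by a standard low-diameter
decomposition, in the style of \cite{CKR}. Note that
$\hgt(a/\tilde a)$ is a pseudometric on $A_x$.

\begin{lemma}[Clustering]\label{lem:cluster}
Let $A$ be a pseudometric space with at most $e^\ell$ points, and let
$\rho>0$. There is a random map $c:A\to A$ which moves no point by more
than $\lceil\ell\rceil\rho$, such that any two points at distance at
most $\rho$ have the same image with probability at least $e^{-2}$.
\end{lemma}
\begin{proof}
Choose $j\in\{1,\dots,\lceil\ell\rceil\}$ and an ordering of $A$,
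uniformly and independently. Let $c(a)$ be the first point of the
closed ball of radius $j\rho$ about $a$, and let $N_j$ be the size of
this ball. Suppose that $\tilde a$ is within $\rho$ of $a$. The images
agree if the first point of the union of the two balls lies in their
intersection. Given $j$, this has probability at least
$N_{j-1}/N_{j+1}$. The product of these quotients over $j$ is at least
$|A|^{-2}$. By the inequality of arithmetic and geometric means, their
average is at least $e^{-2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
Apply Lemma \ref{lem:cluster} with $\rho=C_1H$ to each $A_x$, obtaining
maps $c_x$. Let $\cG$ be the event that
\begin{itemize}
\item $c_1H\le\hgt(\gamma)\le C_1H$ and $c_x(a)=c_x(\tilde a)$;
\item the three pencils $(x,q')$, $(x',q)$ and $(x',\tilde q)$ are
heavy.
\end{itemize}
These three pencils have the same law, so the second condition fails
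with probability $O(\eps)$. By Lemma \ref{lem:height} we can fix the
maps $c_x$ so that $\Pr(\cG)\gg1$. Exchanging $(s,q)$ with
$(\tilde s,\tilde q)$ preserves $\cG$ and the law of the triangle, and
inverts $\gamma$. For $q=(x,a)$ put $y_\omega(q)=f_\omega(a/c_x(a))$.
Then
\begin{equation}\label{eq:y}
 \int_\Omega|y_\omega(q)|\,d\omega\ll\ell H\quad\text{for all }q,\qquad
 f_\omega(\gamma)=y_\omega(q)-y_\omega(\tilde q)\quad\text{on }\cG.
\end{equation}

We use equidistribution in the following form. If $\psi\in L^2(\cL)$
depends only on $(q,x')$, then
\begin{equation}\label{eq:test}
 \E\,\one_\cG\bigl(|\langle\phi(s),\psi\rangle|
   +|\langle\phi(\tilde s),\psi\rangle|\bigr)
 \ll\bigl(\eps H\,\E\|\psi\|^2\bigr)^{1/2}.
\end{equation}
For $\tilde s$, conditioning on $(s,q,q')$ bounds the expectation by
$\E(b\|\psi\|)$, and we apply Cauchy--Schwarz and
Proposition \ref{prop:equi}. For $s$, note that $(s,q',q)$ has the same
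law as $(s,q,q')$ and that its pencil $(x',q)$ determines $\psi$.
Conditioning on that pencil gives the same bound.

\smallskip\noindent\emph{Step 1: intermediate cuts.}
Put $\tau=\delta\ell^{-3}>\theta$. We claim that
\begin{equation}\label{eq:middle}
 \E\,\one_\cG\int_{\eta(W)<\tau}|\chi|\ll\delta^{3/4}\ell^{-2}H.
\end{equation}
Call a cut \emph{intermediate} if $\theta\le\eta(W)<\tau$. Let
$G'_\omega(z,z')$ be the weight of the intermediate cuts of $\omega$
containing $z$ and $z'$. The integral of $|\chi|$ over the intermediate
cuts of $\omega$ is at most the sum of $G'_\omega$ over the four pairs.
On $\cG$, by \eqref{eq:chi} and \eqref{eq:y}, it is also at most
$|y_\omega(q)|+|y_\omega(\tilde q)|+|r_\omega|$. So it is at most
\begin{equation}\label{eq:mins}
 \one_{J_\omega(\tau)}|r_\omega|+\sum_{(s^*,x^*)}
 \Bigl(\min\bigl(G'_\omega(s^*,x^*),|y_\omega(q)|\bigr)
      +\min\bigl(G'_\omega(s^*,x^*),|y_\omega(\tilde q)|\bigr)\Bigr),
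\end{equation}
where $(s^*,x^*)$ runs over the four pairs. By symmetry it is enough to
estimate the minima involving $q$.

The intermediate cuts of $\omega$ containing $x^*$ form a chain, which
we order from largest to smallest. Those also containing $s^*$ form an
initial segment. Define $\psi$ to be $1$ on an initial segment of the
chain, a number in $[0,1]$ on the next cut, and $0$ on all other cuts,
in such a way that $\int\psi\,d\fm_\omega$ is the smaller of
$|y_\omega(q)|$ and the weight of the chain. Then $\psi$ depends only
on $(q,x')$, and $\|\psi\|^2\le\int_\cL\psi\ll\ell H$. Moreover
\[
 \int_\Omega\min\bigl(G'_\omega(s^*,x^*),|y_\omega(q)|\bigr)\,d\omega
 =\int_\cL\psi\,\one_W(s^*)
 =\int_\cL\psi\,\nu(W)+\langle\phi(s^*),\psi\rangle.
\]
The first term on the right is $O(\tau\ell H)$, and \eqref{eq:test}
applies to the second. We bound the first term of \eqref{eq:mins} by
\eqref{eq:rare}, and the small cuts by Lemma \ref{lem:small}. Since
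$H\gg1$, the left side of \eqref{eq:middle} is
\[
 \ll\bigl(\tau\ell+\sqrt{\eps\ell}+\tau^{3/4}+\eps\bigr)H
 \ll\delta^{3/4}\ell^{-2}H.
\]

\smallskip\noindent\emph{Step 2: a direction correlated with the step.}
Let $\lambda_\omega(x)$ be the average of $|y_\omega(x,a)|$ over
$a\in A_x$. For $q=(x,a)$ put
\[
 u_\omega(q)=\operatorname{sgn}(y_\omega(q))
 \log\left(1+\frac{|y_\omega(q)|}{\lambda_\omega(x)}\right),
\]
reading $0/0$ as $0$. Then $|u_\omega(q)|\le\log(1+m)\le\ell$, and
$u_\omega(q)$ is constant on each $\Omega_v$. The derivative of
$y\mapsto\operatorname{sgn}(y)\log(1+|y|/\lambda)$ is
$1/(\lambda+|y|)$. Hence on $\cG$, by \eqref{eq:y} and Cauchy--Schwarz,
\[
 \int_\Omega f_\omega(\gamma)
   \bigl(u_\omega(q)-u_\omega(\tilde q)\bigr)\,d\omega
 \ge\int_\Omega\frac{f_\omega(\gamma)^2\,d\omega}
   {\lambda_\omega(x)+|y_\omega(q)|+|y_\omega(\tilde q)|}
 \gg\frac{\hgt(\gamma)^2}{\ell H}\gg\frac H\ell.
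\]
Take expectations over $\cG$ and use the symmetry between $(s,q)$ and
$(\tilde s,\tilde q)$. Since $r_\omega$ has integral zero on each
$\Omega_v$, the first identity in \eqref{eq:chi} gives
\begin{equation}\label{eq:signal}
 \frac H\ell\ll
 \E\,\one_\cG\int_\Omega f_\omega(\gamma)u_\omega(q)\,d\omega
 =\E\,\one_\cG\int_\cW u_\omega(q)\,\chi.
\end{equation}

\smallskip\noindent\emph{Step 3: the contradiction.}
By \eqref{eq:middle}, the cuts with $\eta(W)<\tau$ contribute
$O(\delta^{3/4}H/\ell)$ to the right side of \eqref{eq:signal}. The
integral over the other cuts equals
$\langle\phi(s)-\phi(\tilde s),\psi\rangle$, where
\[
 \psi=u_\omega(q)\bigl(\one_W(x)-\one_W(x')\bigr)\one\{\eta(W)\ge\tau\}.
\]
This vector depends only on $(q,x')$, and $\E\|\psi\|^2\ll\ell^2H/\tau$
by \eqref{eq:laws} and \eqref{eq:H}. By \eqref{eq:test}, these cuts
contribute
\[
 \ll\ell H\sqrt{\eps/\tau}=\delta H/\ell.
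\]
As $0<H<\infty$, inequality \eqref{eq:signal} yields
$1\ll\delta^{3/4}$. This is false for small $\delta$. The supposition
made after \eqref{eq:parameters} therefore fails, and
\[
 |T|>\frac{\eps^5n}{100\ell}=\frac{\delta^{15}n}{100\,\ell^{36}}.
\]
This proves Proposition \ref{prop:regular}, and with it Theorems
\ref{thm:main} and \ref{thm:forms}.
\end{proof}

\begin{remark}[What remains open]\label{rem:open}
We neither prove nor disprove the bound $|\Lambda(P)|\gg N$. Logarithms
enter in the pigeonholing of Section \ref{sec:reduction}, in the
potential of Lemma \ref{lem:clean}, and in the size of the clusters and
of $u_\omega$. Our argument also gives no pinned bound, because
hypothesis (b) uses the fact that all pins share one set of values. For
the pinned quantity $\max_p|p\cdot P|$ some loss is necessary, by the
construction in \cite{Lu1}. Finally, the example $P=\mathbb F_q^2$
shows that Theorem \ref{thm:forms} needs characteristic zero. In the
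proof this enters through the infinite places, which give $H\gg1$.
\end{remark}

\end{document}
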